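\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\tors}{\mathcal{A}}
\newcommand{\erre}{\mathbb{R}}
\newcommand{\res}{\,\llcorner\,}

\begin{document}

\title[Torsional rigidity of arbitrary domains]{Torsional rigidity of arbitrary domains in area-minimizing submanifolds under variable curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

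\begin{abstract}
We prove sharp isoperimetric and Saint-Venant inequalities for all domains in area-minimizing submanifolds $P^m$ of a Cartan--Hadamard manifold $N^n$, for $m\geq3$ and in every codimension. The sectional curvatures of $N$ are bounded from above by those of a warped product model space with non-positive, non-increasing radial curvature, and each domain is compared with its Schwarz symmetrization in that model. The comparison holds for all such $N$ and $P$ if and only if the model is balanced from above. When the radial curvature is strictly decreasing we determine the domains for which equality holds. We also bound the higher exit time moments, the fundamental tone and the average mean exit time.
\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be a precompact smooth domain in a Riemannian manifold, and let $E$ solve
\begin{equation}\label{poisson}
\Delta E=-1\ \text{ in } D,\qquad E=0\ \text{ on }\partial D.
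\end{equation}
Thus $E$ is the mean exit time of Brownian motion from $D$. Its integral $\tors_1(D)=\int_DE$ is the \emph{torsional rigidity} of $D$. In Euclidean space, balls maximize $\tors_1$ among domains of given volume; this is the Saint-Venant inequality \cite{PS}.

Markvorsen and Palmer \cite{MP}, and Hurtado, Markvorsen and Palmer \cite{HMP}, studied this problem on submanifolds $P^m$ of a manifold $N^n$ with a pole, whose curvature is controlled by that of a model space $M^m_w$ with metric $dr^2+w(r)^2g_{S^{m-1}}$. For minimal $P$, an upper curvature bound and a suitably balanced model, they obtain
\begin{equation}\label{SV}
\tors_1(D)\leq\tors_1(D^*),
\end{equation}
where $D^*\subset M_w^m$ is the centered ball with the volume of $D$. Their domain $D$ has to be an extrinsic ball about the pole.

The Saint-Venant problem itself concerns all domains, and calls for an isoperimetric inequality for all domains. For $P=N$ and a constant curvature bound this is the generalized Cartan--Hadamard conjecture. After work of Weil, Bol, Kleiner \cite{Kl}, Croke \cite{Cr} and Chen, Ghomi and Wang \cite{CGW}, it was recently proved in \cite{O1}; see also \cite{ADNR}. For area-minimizing $P$, the \emph{Euclidean} isoperimetric inequality is due to Almgren \cite{Al} in $\erre^n$ and is proved in \cite{O2,Ly} in non-positive curvature. Schulze \cite{Sc} had treated $m=3$, including negative constant bounds, and Lytchak \cite{Ly} asks about non-zero constant bounds in general. Variable curvature has been studied on surfaces \cite{BC,MHH} and within the model spaces themselves \cite{BM,Br1}.

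In this paper we treat variable curvature bounds, in every dimension $m\geq3$ and every codimension. Suppose that the radial curvature of the model is non-positive and non-increasing, that the model is balanced from above in the sense of \cite{MP,HMP}, and that each sectional curvature of $N$ is at most that of the corresponding plane in the model. We show that every integral $(m-1)$-cycle in $N$ satisfies the filling inequality of $M_w^m$ (Theorem \ref{thmFill}). Consequently,
\[
\Vol(\partial D)\geq\Vol(\partial D^*)\qquad\text{and}\qquad\tors_1(D)\leq\tors_1(D^*)
\]
for \emph{every} domain $D$ in \emph{every} area-minimizing $P^m\subseteq N$ (Theorem \ref{thmMain}). Neither $D$ nor $P$ has to contain the pole. The balance condition, used in \cite{MP,HMP} as a sufficient condition, turns out to be necessary (Theorem \ref{thmIntr}).

Following Almgren and Kleiner, we reduce the problem to a lower bound for the mass of a cycle with bounded mean curvature. The sharp Sobolev inequality which gives this bound in \cite{O1} depends on having a constant curvature bound. We therefore freeze the radial curvature of the model at the relevant radius, and make a radial conformal change of $N$ which turns the variable bound into a constant one. This creates error terms depending on the unknown position of the cycle. The main step, Lemma \ref{lemKey}, is the construction of a radial vector field whose first variation absorbs these terms with no loss.

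We do not settle \eqref{SV} for minimal submanifolds which are not area-minimizing, and we do not treat $m=2$ or positively curved models. For non-minimizing submanifolds of $\erre^n$, see \cite{Br2,HX,LWZ}.

\subsection*{Outline of the paper}
Section 2 fixes the comparison setting. Section 3 contains the isoperimetric inequality, and Section 4 the symmetrization argument. The main theorem is proved in Section 5. Section 6 gives the intrinsic version together with its converse, and Section 7 concerns the average mean exit time.

\section{Preliminaries and Comparison Setting}

Throughout, $3\leq m\leq n$, $k=m-1$, and $\sigma_j$ is the volume of the unit sphere $S^j$. Domains are precompact, connected and smooth.

\subsection{Model spaces}
Let $w$ be smooth and odd, with $w'(0)=1$ and $w>0$ on $(0,\infty)$. The model $M_w^m$ has radial curvature $-a$, curvature $-\tau$ on planes tangent to its distance spheres, and spheres of mean curvature $\eta$, where
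\[
a=\frac{w''}{w},\qquad \tau=\frac{w'^2-1}{w^2}=\eta^2-\frac1{w^2},\qquad\eta=\frac{w'}w .
\]
Let $B_r^w$ be the centered ball of radius $r$. The isoperimetric quotient $q$ and the profile $I_w$ are defined by
\[
q(r)=\frac{\int_0^rw^k}{w(r)^k},\qquad I_w(\Vol B_r^w)=\sigma_kw(r)^k .
\]
Then $I_w'(\Vol B^w_r)=k\eta(r)$ and $q'=1-k\eta q$. The mean exit time from $B_R^w$ is $\int_r^Rq$, so that $\tors_1(B_R^w)=\int_{B_R^w}q^2$.

\begin{definition}
The model is \emph{admissible} if $a$ is non-negative and non-decreasing.
\end{definition}

In that case $0\leq\tau\leq a$, because $\tau w^2=\int_0^ra\,d(w^2)$. Moreover
\begin{equation}\label{etamono}
(w^2\eta')'=w^2a'\geq0 .
\end{equation}

\subsection{The curvature bound}
Let $N^n$ be a Cartan--Hadamard manifold, let $p\in N$, and let $r$ be the distance from $p$. For a two-plane $\Pi\subset T_xN$ with $x\neq p$, let $\xi(\Pi)$ be the squared length of the projection of $\nabla r$ to $\Pi$.

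\begin{definition}
We say that $N$ is \emph{dominated by $w$} if
\begin{equation}\label{dom}
K_N(\Pi)\leq-a(r)\,\xi(\Pi)-\tau(r)\bigl(1-\xi(\Pi)\bigr)\qquad\text{for all }\Pi .
\end{equation}
\end{definition}

Equality holds in \eqref{dom} when $N=M_w^n$. For an admissible model, the simpler condition $K_N\leq-a(r)$ on all planes implies \eqref{dom}. Since \eqref{dom} includes the radial bound, Hessian comparison \cite{GW} gives
\begin{equation}\label{hess}
\Hess r\geq\eta(r)\,(g-dr^2).
\end{equation}

\begin{remark}\label{remSturm}
If two models satisfy $0\leq a_1\leq a_2$, then $w_1\leq w_2$ and $\eta_1\leq\eta_2$ by Sturm comparison, and hence $\tau_1\leq\tau_2$. So a manifold dominated by $w_2$ is dominated by $w_1$.
\end{remark}

\subsection{The balance condition}
As in \cite{MP,HMP}, the model is \emph{balanced from above} if $q'\geq0$.

\begin{lemma}\label{lemBal}
For an admissible model the following are equivalent:
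\begin{enumerate}[(i)]
\item $\eta'\leq0$;
\item $M_w^m$ is balanced from above;
\item $\tors_1(B_r^w)/\Vol(B_r^w)$ is non-decreasing in $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under (i), $w^k=\int_0^rk\eta w^k\geq k\eta\int_0^rw^k$, which is (ii). The quotient in (iii) is the mean of $q^2$ over $B_r^w$, so (ii) implies (iii).

Suppose that (i) fails. By \eqref{etamono}, $\eta'\geq C/w^2$ for large $r$, with $C>0$. So $\eta$ eventually increases to some $\eta_\infty\leq\infty$. By L'Hospital's rule $q\to q_\infty=1/(k\eta_\infty)$, and the quotient in (iii) tends to $q_\infty^2$. If $q_\infty=0$, then (iii) fails. Otherwise, for large $r$,
\[
\eta_\infty-\eta\geq C\int_r^\infty w^{-2}\geq\frac{C}{2\eta_\infty w^2}.
\]
As $k\geq2$, it follows that $(q-q_\infty)w^k=\int_0^r(1-\eta/\eta_\infty)w^k\to\infty$. Hence $\int_0^r(q^2-q_\infty^2)w^k\to\infty$. The quotient thus eventually exceeds its limit, and (iii) fails again.
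\end{proof}

Besides the space forms of non-positive curvature, examples are given by $w=\sinh r/\cosh^\nu r$ with $0<\nu\leq1/3$. Here $\eta=\coth r-\nu\tanh r$ and $a=1-3\nu+\nu(1+\nu)\tanh^2r$. For $\nu=1/3$ the best constant curvature bound is $0$, although $I_w$ grows linearly.

\subsection{Comparison constellations}
All currents below are integral and compactly supported. We use their standard theory as in \cite{Fe}. The mass is denoted by $\Mass$, and for a cycle $S$ we put $\Fill(S)=\inf\{\Mass(T):\partial T=S\}$. The infimum is attained, since the nearest point projection onto a closed ball of $N$ is $1$-Lipschitz.

An oriented embedded submanifold $P^m\subseteq N$ is \emph{area-minimizing} if $\Vol(D)=\Fill(\partial D)$ for every domain $D\subset P$. Calibrated submanifolds and $N$ itself are examples.

\begin{definition}
The triple $\{N^n,P^m,M_w^m\}$ is a \emph{minimizing comparison constellation} if $M^m_w$ is admissible and balanced from above, $N$ is dominated by $w$, and $P$ is area-minimizing in $N$.
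\end{definition}

We use the Euclidean filling inequality, and only for cycles of small mass.

\begin{theorem}[\cite{O2}, {\cite[Theorem 1.1]{Ly}}]\label{thmEuc}
Every $j$-cycle $S$, $j\geq1$, in a Cartan--Hadamard manifold satisfies
\[
\Fill(S)\leq c_j\Mass(S)^{(j+1)/j},\qquad c_j=(j+1)^{-1}\sigma_j^{-1/j}.
\]
\end{theorem}

\section{Isoperimetric results}

The aim of this section is the following inequality.

\begin{theorem}\label{thmFill}
Let $M_w^m$ be admissible and balanced from above, and let $N^n$ be dominated by $w$. Then every $(m-1)$-cycle $S$ in $N$ satisfies
\[
\Mass(S)\geq I_w(\Fill S).
\]
\end{theorem}

\subsection{Almost minimal cycles}
We call a non-zero $k$-cycle $S$ \emph{$\Lambda$-minimal} if there is $\delta>0$ such that
\begin{equation}\label{lambdamin}
\Mass(S)\leq\Mass(S')+\Lambda\Fill(S-S')
\end{equation}
for all cycles $S'$ with $\Fill(S-S')<\delta$. We write $\mu$ for the mass measure of $S$, and $\nabla^S$, $\nabla^\perp$ for the tangential and normal parts of the gradient. For $k\geq3$ we put
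\[
2^*=\frac{2k}{k-2},\qquad\kappa=2^*-2=\frac4{k-2},\qquad Y_k=k\sigma_k^{2/k}.
\]
The next lemma follows the treatment of extremal cycles in \cite{Al,O2,Ly}.

\begin{lemma}\label{lemCycle}
Let $S$ be $\Lambda$-minimal.
\begin{enumerate}[(a)]
\item There is a normal field $H$ with $|H|\leq\Lambda/k$ such that
\[
\int\Div_SX\,d\mu=-k\int\langle H,X\rangle\,d\mu\qquad\text{for all $C^1$ vector fields $X$.}
\]
\item If $k\geq3$, then for each $\epsilon>0$ there is $C_\epsilon$ such that
\[
(Y_k-\epsilon)\|v\|_{2^*}^2\leq\int\bigl(\kappa|\nabla^Sv|^2+C_\epsilon v^2\bigr)d\mu\qquad\text{for all }v\in C^\infty(N).
\]
\item If $k\geq3$, a sequence of smooth functions with $\int(|\nabla^Sv_j|^2+v_j^2)\,d\mu$ bounded has a subsequence converging in $L^2(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $S_t$ be the image of $S$ under the flow of $X$. The homotopy formula gives $\Fill(S-S_t)\leq|t|\int|X^\perp|\,d\mu+o(t)$. Hence $|\int\Div_SX\,d\mu|\leq\Lambda\int|X^\perp|\,d\mu$, and (a) follows by duality.

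(b) Let $S\res\Omega$ be an integral current with $\mu(\Omega)$ small. Let $T$ be a least mass filling of its boundary, so that $\Mass(T)\leq\mu(\Omega)$. Put $S'=S-S\res\Omega+T$. By Theorem \ref{thmEuc}, $\Fill(S-S')\leq c_k(2\mu(\Omega))^{1+1/k}$. Thus \eqref{lambdamin} and Theorem \ref{thmEuc} yield
\[
\mu(\Omega)\leq c_{k-1}\Mass\bigl(\partial(S\res\Omega)\bigr)^{k/(k-1)}+C\mu(\Omega)^{1+1/k}.
\]
So sets of small measure satisfy the isoperimetric inequality of $\erre^k$, up to a factor which tends to $1$ as their measure tends to $0$.

Suppose that $\mu(\{v\neq0\})$ is small, and apply this to the superlevel sets of $|v|$. The coarea formula and the P\'olya--Szeg\H{o} argument give $\int|\nabla^Sv|^2d\mu\geq(1-\epsilon/Y_k)\int_{\erre^k}|\nabla v^*|^2$, where $v^*$ is the Euclidean symmetrization of $|v|$. The sharp Sobolev inequality \cite{Ta1} reads $\kappa\int|\nabla v^*|^2\geq Y_k\|v^*\|_{2^*}^2$. This proves (b) for such $v$.

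In general, take finitely many smooth $\chi_i$, with supports of small measure, such that $\sum\chi_i^2=1$ near the support of $S$. Then use $\|v\|_{2^*}^2\leq\sum\|\chi_iv\|_{2^*}^2$ and $\sum|\nabla^S(\chi_iv)|^2=|\nabla^Sv|^2+v^2\sum|\nabla^S\chi_i|^2$.

(c) Fix $t_0>0$, and let $Z=S\times[-t_0,t_0]$, with multiplicity $\vartheta$. For Lipschitz $u$, the current $Z\res\{t<u(x)\}$ is integral, and its boundary has mass at most $2\Mass(S)+\int|\nabla^Su|\,d\mu$. Let $\chi_j$ be the indicator function of $\{t<v_j(x)\}$. After passing to a subsequence, $\chi_j\to\chi$ weakly$^*$ in $L^\infty(\|Z\|)$.

The product $\chi_{j_1}\cdots\chi_{j_l}$ corresponds to $u=\min_iv_{j_i}$, so the boundary masses are bounded for each fixed $l$. Let the indices tend to infinity one after another. The closure theorem shows that $Z\res\chi^l$ is integral. Thus $\vartheta\chi^l$ is an integer almost everywhere for every $l$, which forces $\chi\in\{0,1\}$. Hence $\chi_j\to\chi$ in $L^1$, and the truncations of $v_j$ at $\pm t_0$ converge in $L^1(\mu)$. Since $(v_j)$ is bounded in $L^{2^*}$ by (b), a diagonal argument proves (c).
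\end{proof}

\subsection{A conformal inequality}
We next adapt to cycles the Sobolev inequality of \cite[Theorem 3.1]{O1}. The comparison maps in the proof are taken from \cite[Section 2]{O1}, and the second variation argument is that of Frank and Lieb \cite{FL}. For smooth submanifolds see also \cite{CaM,ChM}.

\begin{proposition}\label{propConf}
Let $S$ be $\Lambda$-minimal and let $\psi\in C^\infty(N)$. Suppose that $\tilde g=e^{2\psi}g$ is complete, with sectional curvature at most $-b^2\leq0$. Then
\begin{equation}\label{conf}
\int\Bigl(|H-\nabla^\perp\psi|^2+\frac{k-2}k|\nabla^S\psi|^2-b^2e^{2\psi}\Bigr)d\mu\geq\sigma_k^{2/k}\Mass(S)^{1-2/k}.
\end{equation}
\end{proposition}

\begin{proof}
With respect to $\tilde g$, the cycle has mass measure $\tilde\mu=e^{k\psi}\mu$ and mean curvature $\tilde H=e^{-2\psi}(H-\nabla^\perp\psi)$. Parts (b) and (c) of Lemma \ref{lemCycle} remain true for $\tilde g$, as one sees by applying them to $e^{(k-2)\psi/2}v$. In Steps 1--3 all quantities refer to $\tilde g$ and $\tilde\mu$.

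\emph{Step 1: comparison maps.} Let $\operatorname{sn}(t)=\sinh(bt)/b$, or $\operatorname{sn}(t)=t$ if $b=0$, and let $\operatorname{cs}=\operatorname{sn}'$. For $y\in N$ and $\lambda>0$ use polar coordinates $(\rho,\omega)$ about $y$, and put
\[
z=\lambda\frac{\operatorname{sn}(\rho/2)}{\operatorname{cs}(\rho/2)},\qquad
\Phi=\frac{(2z\omega,\,1-z^2)}{1+z^2},\qquad
f=e^u=\frac{\lambda}{F},
\]
where $F=1+(\lambda^2+b^2)\operatorname{sn}^2(\rho/2)$. The map $\Phi$ is smooth and takes values in the unit sphere of $T_yN\oplus\erre$. We have
\begin{equation}\label{maps}
|d\Phi(X)|\leq f|X|,\qquad
\Hess u\leq du^2-\tfrac12\bigl(b^2+f^2+|\nabla u|^2\bigr)\tilde g .
\end{equation}
The first inequality is Rauch's theorem, since in constant curvature $\Phi$ is conformal with factor $f$. The second follows from the Hessian comparison $\Hess F\geq\frac12(\lambda^2+b^2)\operatorname{cs}(\rho)\tilde g$ and the identity $(\lambda^2+b^2)\operatorname{cs}(\rho)F=b^2F^2+\lambda^2+|\nabla F|^2$.

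Given a compactly supported probability measure without atoms, one can choose $(y,\lambda)$ so that $\Phi$ has mean zero. Indeed, regard the mean of $\Phi$ as a vector field on the product of a large closed ball and an interval $[\lambda_0,\lambda_1]$. For small $\lambda_0$ and large $\lambda_1$ it points inward along the boundary, so it has a zero.

\emph{Step 2: first variation.} The first variation formula for $v^2\nabla u$, together with \eqref{maps}, gives
\begin{align*}
0\leq\int\Bigl(&4v\langle\nabla^Sv,\nabla^Su\rangle-(k-2)v^2|\nabla^Su|^2\\
&+kv^2\bigl(2\langle\tilde H,\nabla^\perp u\rangle-|\nabla^\perp u|^2-b^2-f^2\bigr)\Bigr).
\end{align*}
If $k=2$, take $v=1$ to get $\int(|\tilde H|^2-b^2)\geq\int f^2$. Choose a point $y$ at which $S$ has an approximate tangent plane of multiplicity at least one, and let $\lambda\to\infty$. Then $\liminf\int f^2\geq\int_{\erre^2}(1+|x|^2/4)^{-2}=4\pi$, which proves \eqref{conf}.

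If $k\geq3$, completing the squares gives
\begin{equation}\label{square}
Q(v):=\int\Bigl(\kappa|\nabla^Sv|^2+k(|\tilde H|^2-b^2)v^2\Bigr)\geq k\int f^2v^2 .
\end{equation}

\emph{Step 3: $Q(v)\geq Y_k\|v\|_{2^*}^2$.} Let $\mathcal H$ be the closure in $L^2$ of the set of pairs $(v,\nabla^Sv)$ with $v$ smooth. Lemma \ref{lemCycle}(b), (c), inequality \eqref{square} and multiplication by smooth functions all extend to $\mathcal H$ by continuity.

Suppose that the claim fails. Then, for small $\epsilon>0$, the infimum $Y$ of $Q_\epsilon(v)=Q(v)+\epsilon\int v^2$ on $\{\|v\|_{2^*}=1\}$ lies in $[0,Y_k)$. A minimizing sequence has a subsequence which converges to some $v$ weakly in $\mathcal H$, strongly in $L^2$ and almost everywhere. Put $\beta=\int|v|^{2^*}$. Lemma \ref{lemCycle}(b) and the Br\'ezis--Lieb lemma \cite{BL} give
\[
Y\geq Q_\epsilon(v)+Y_k(1-\beta)^{2/2^*}\geq Y\beta^{2/2^*}+Y_k(1-\beta)^{2/2^*}.
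\]
Hence $\beta=1$, and $v$ is a minimizer.

Choose $(y,\lambda)$ with $\int|v|^{2^*}\Phi=0$. The second variation in the direction $v\Phi_i$ gives $Q_\epsilon(v\Phi_i)\geq(2^*-1)Y\int|v|^{2^*}\Phi_i^2$. We sum over $i$ and use $\sum\Phi_i^2=1$, which yields $Y+\kappa\int v^2|\nabla^S\Phi|^2\geq(1+\kappa)Y$. By \eqref{maps} and \eqref{square},
\[
Y\leq k\int f^2v^2\leq Q(v)=Y-\epsilon\int v^2,
\]
a contradiction.

Finally, Step 3 with $v=e^{-(k-2)\psi/2}$ is precisely \eqref{conf}.
\end{proof}

\subsection{Freezing the model}\label{secFreeze}
Assume the hypotheses of Theorem \ref{thmFill}. Fix $R>0$ and put $b=\sqrt{a(R)}$. In this subsection we replace $a$ by $\min\{a,b^2\}$, and $w$ by the corresponding $C^2$ warping function. This does not change $w$ on $[0,R]$, and $N$ is still dominated by $w$, by Remark \ref{remSturm}. A dot denotes the operator $w\,d/dr$, and we write $A=w'$.

If $b>0$, define $t$, $\tilde w$, $\psi$ and $B$ by
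\[
t(r)=\int_r^\infty\frac{d\rho}{w(\rho)},\qquad
\tilde w=e^\psi w=\frac1{b\sinh t},\qquad B=\coth t .
\]
If $b=0$, put $\psi=0$ and $B=1$. In both cases
\begin{equation}\label{gauge}
\dot\psi=B-A,\qquad\dot B=B^2-1=b^2e^{2\psi}w^2,\qquad B(0)=1 .
\end{equation}
This conformal change makes the frozen model a space form. Radial conformal changes were used to improve constant curvature bounds by Lytchak and Stadler \cite{LS}.

\begin{lemma}\label{lemGauge}
We have $0\leq\psi'\leq b^2r$ and $B^2-1\leq b^2w^2$. Inequality \eqref{conf} holds with $\psi=\psi(r)$ for every $\Lambda$-minimal cycle in $N$.
\end{lemma}

\begin{proof}
We may assume $b>0$. Let $U=B-A$. Since $\dot A=aw^2\geq\tau w^2=A^2-1$, we have $\dot U\leq U(A+B)$. This says that $U/(w\tilde w)$ is non-increasing. As $r\to\infty$ we have $\eta\to b$ and $tw\to1/b$, so $\psi\to0$ and $U/(w\tilde w)\to0$. Hence $U\geq0$, that is, $\psi'\geq0$, and therefore $\psi\leq0$. Now \eqref{gauge} gives $\dot U\leq B^2-1\leq b^2w^2$, so that $U\leq b^2rw$.

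Suppose first that the frozen $w$ is smooth. Then $t+\log r$, and hence $\psi$, is a smooth even function of $r$. As $\psi$ is bounded, $\tilde g=e^{2\psi}g$ is smooth and complete. By $\psi'\geq0$, \eqref{hess} and \eqref{dom},
\begin{align*}
e^{2\psi}\tilde K(\Pi)&=K_N(\Pi)-\operatorname{tr}_\Pi\Hess\psi-(1-\xi)\psi'^2\\
&\leq-\xi\,(a+\psi''+\eta\psi')-(1-\xi)(\tau+2\eta\psi'+\psi'^2).
\end{align*}
By \eqref{gauge}, both $a+\psi''+\eta\psi'$ and $\tau+2\eta\psi'+\psi'^2$ equal $(B^2-1)/w^2=b^2e^{2\psi}$. So $\tilde K\leq-b^2$, and Proposition \ref{propConf} applies.

In general, approximate the frozen $a$ uniformly from below by smooth non-decreasing functions which agree with $a$ near $0$ and are constant on $[R,\infty)$. The corresponding models dominate $N$. The corresponding functions $be^\psi$ and $\psi'$ converge for $r>0$, and they are locally uniformly bounded by the first paragraph. So \eqref{conf} passes to the limit.
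\end{proof}

Assume now that $\eta'(R)<0$. Put $h=\eta(R)$, and let $\alpha>0$ be given by
\[
\alpha^2=(h^2-b^2)\,w(R)^2=-w(R)^2\eta'(R).
\]
The function $A^2-b^2w^2$ has derivative $2wA(a-b^2)\leq0$. It equals $1$ at $r=0$ and $\alpha^2$ on $[R,\infty)$. Therefore
\begin{equation}\label{tangent}
\alpha\leq1,\qquad A\geq A_0:=\sqrt{\alpha^2+b^2w^2}.
\end{equation}
We define
\[
\gamma=\alpha^{-2}-1\geq0,\qquad L=hw,\qquad G=\gamma(L+A_0),\qquad\varphi=G-2(B-A_0).
\]
The radial field mentioned in the Introduction is $(\varphi/w)\nabla r$.

\begin{lemma}\label{lemKey}
We have $\varphi\geq(1-\alpha)^2/\alpha$. For $r>0$ and $c,s\geq0$ with $c^2+s^2=1$, let
\begin{align*}
\mathcal V&=(h+\psi'c)^2+\frac{k-2}k\psi'^2s^2-b^2e^{2\psi},\\
\mathcal M&=\frac1{w^2}\Bigl(\varphi\,(Lc-A)+\frac{s^2}k(2A\varphi-\dot\varphi)\Bigr),\\
\mathcal R&=\frac1{w^2}\Bigl(2(A-A_0)Lc+\frac12GL(1-c)^2\Bigr)\geq0 .
\end{align*}
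Then $\mathcal V+\mathcal M+\mathcal R\leq w(R)^{-2}$.
\end{lemma}

\begin{proof}
By \eqref{tangent}, $\dot L=LA\geq LA_0$ and $\dot A_0=b^2w^2A/A_0\geq b^2w^2$. Hence
\begin{equation}\label{phidot}
\dot\varphi\geq\gamma LA_0+(\gamma+2)b^2w^2-2(B^2-1).
\end{equation}
The right side is non-negative by Lemma \ref{lemGauge}. Since $\varphi(0)=(\gamma+2)\alpha-2=(1-\alpha)^2/\alpha$, the first assertion follows.

Put $U=B-A$ and $U_0=B-A_0$, so that $0\leq U\leq U_0$. By \eqref{gauge},
\begin{align*}
w^2(\mathcal V+\mathcal M)={}&L^2+1-B^2+(\varphi+2U)Lc\\
&+\Bigl(1-\frac{2s^2}k\Bigr)(U^2-A\varphi)-\frac{s^2}k\dot\varphi .
\end{align*}
Here $\varphi+2U=G-2(A-A_0)$, and $1-2s^2/k\geq0$ because $k\geq2$. Using $\varphi\geq0$ and $(1+\gamma)\alpha^2=1$, we find
\begin{align*}
U^2-A\varphi\leq Z:=U_0^2-A_0\varphi&=B^2-A_0^2-A_0G\\
&=B^2-1-(1+\gamma)b^2w^2-\gamma LA_0 .
\end{align*}
By \eqref{phidot} and $bw\leq L$,
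\[
-2Z-\dot\varphi\leq\gamma(b^2w^2+LA_0)\leq GL .
\]
Consequently
\[
w^2(\mathcal V+\mathcal M)+2(A-A_0)Lc\leq L^2-(1+\gamma)b^2w^2-\gamma LA_0+GL\Bigl(c+\frac{s^2}k\Bigr).
\]
Finally, $c+s^2/k\leq1-\frac12(1-c)^2$ and $GL-\gamma LA_0=\gamma L^2$. Thus
\[
w^2(\mathcal V+\mathcal M+\mathcal R)\leq(1+\gamma)(h^2-b^2)w^2=\frac{w^2}{w(R)^2}.\qedhere
\]
\end{proof}

\subsection{The mass of a cycle with bounded mean curvature}

\begin{theorem}\label{thmMass}
Under the hypotheses of Theorem \ref{thmFill}, let $S$ be $\Lambda$-minimal for some $\Lambda$. Suppose that $|H|\leq\eta(R)$, where $\eta'(R)<0$. Then
\[
\Mass(S)\geq\sigma_kw(R)^k .
\]
If equality holds and $a$ is strictly increasing, then $S$ is supported in $\{r=R\}$.
\end{theorem}

\begin{proof}
Freeze the model at $R$, and use the notation of Subsection \ref{secFreeze} with $c=|\nabla^\perp r|$ and $s=|\nabla^Sr|$. By Lemma \ref{lemGauge}, $\mathcal V$ is bounded on the support of $S$, and
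\begin{equation}\label{lower}
\int\mathcal V\,d\mu\geq\sigma_k^{2/k}\Mass(S)^{1-2/k}.
\end{equation}
Let $\chi(r)$ be smooth and non-decreasing, equal to $0$ near $0$ and to $1$ for $r\geq\epsilon$. Put $X=\chi\,(\varphi/w)\nabla r$. Since $\varphi\geq0$ and $\chi'\geq0$, inequality \eqref{hess} gives
\[
\Div_SX\geq\frac{\chi}{w^2}\bigl(kA\varphi-(2A\varphi-\dot\varphi)s^2\bigr).
\]
Also $-\langle H,X\rangle\leq\chi\varphi Lc/w^2$. Hence $\int\chi\mathcal M\,d\mu\geq0$ by Lemma \ref{lemCycle}(a). Lemma \ref{lemKey} now yields
\begin{equation}\label{upper}
0\leq\int\chi\mathcal M\,d\mu+\int\chi\mathcal R\,d\mu\leq\int\chi\,\bigl(w(R)^{-2}-\mathcal V\bigr)d\mu .
\end{equation}
Letting $\epsilon\to0$, we obtain $\int\mathcal V\,d\mu\leq\Mass(S)/w(R)^2$. Together with \eqref{lower}, this is the asserted bound.

In the case of equality, the right side of \eqref{upper} tends to $0$. So $\mathcal R=0$ almost everywhere and $\int\chi\mathcal M\,d\mu\to0$. If the original $a$ is strictly increasing, then $\alpha<1$, so that $G>0$ and $\varphi>0$, and moreover $A>A_0$ on $[0,R)$. Thus $c=1$ and $r\geq R$ almost everywhere. Then $\mathcal M=\varphi\,(h-\eta)/w$, which vanishes for $r=R$ and is positive for $r>R$. Hence $r=R$ almost everywhere.
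\end{proof}

\begin{proof}[Proof of Theorem \ref{thmFill}]
Suppose that a cycle $S_0$ violates the inequality. Choose a closed ball $\mathcal B$ containing its support, put $v_0=\Fill S_0$ and $J(v)=I_w(\min\{v,v_0\})$, and let
\[
\theta=\inf\Bigl\{\frac{\Mass(S)}{J(\Fill S)}:\ S\neq0\text{ is a $k$-cycle in }\mathcal B\Bigr\}<1 .
\]
A minimizing sequence has bounded mass. Its filling volumes stay away from $0$, by Theorem \ref{thmEuc} and because $I_w$ is asymptotic to the Euclidean profile at $0$. A subsequence converges in the flat norm, and hence, again by Theorem \ref{thmEuc}, in the distance $\Fill(S-S')$. So the infimum is attained by a cycle $S\neq0$. Define $R$ by $\Vol B_R^w=v_1:=\min\{\Fill S,v_0\}$. Then
\begin{equation}\label{small}
\Mass(S)=\theta\,\sigma_kw(R)^k .
\end{equation}

Fix $\theta'\in(\theta,1)$, and let $S'$ be any cycle in $N$ for which $d=\Fill(S-S')$ is small. The nearest point projection of $S'$ to $\mathcal B$ has mass at most $\Mass(S')$ and filling volume at least $\Fill S-d$. Hence
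\[
\Mass(S)-\Mass(S')\leq\theta\bigl(I_w(v_1)-I_w(v_1-d)\bigr)\leq\theta'k\eta(R)\,d .
\]
So $S$ is $\Lambda$-minimal with $\Lambda=\theta'k\eta(R)$, and $|H|\leq\theta'\eta(R)$.

By Lemma \ref{lemBal}, $\eta'\leq0$. If $\eta'(R)<0$, then Theorem \ref{thmMass} contradicts \eqref{small}. If $\eta'(R)=0$, then \eqref{etamono} shows that $\eta$ is constant on $[R,\infty)$, so $\eta\geq\eta(R)$ everywhere. The first variation along $\chi\nabla r$, with $\chi$, $c$, $s$ as above, then gives
\[
\int\chi\,(k-s^2)\,d\mu\leq\theta'\int\chi\,kc\,d\mu .
\]
This is impossible for small $\epsilon$, since $k-s^2$ is positive and at least $kc$.
\end{proof}

\section{Symmetrization into model spaces}

Let $D$ be a domain in an $m$-manifold. Its Schwarz symmetrization $D^*$ is the centered ball of the same volume in $M_w^m$. For $u\geq0$ on $D$, let $u^\sharp$ be the non-increasing rearrangement of $u$ on $[0,\Vol D]$, and let $u^*(r)=u^\sharp(\Vol B_r^w)$ be the corresponding radial function on $D^*$.

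The exit time moments of $D$ are $\tors_j(D)=\int_DE_j$, where $E_0=1$ and, for $j\geq1$,
\[
\Delta E_j=-jE_{j-1}\ \text{ in }D,\qquad E_j=0\ \text{ on }\partial D .
\]
We write $E_j^w$ for the same functions on $D^*$. The passage from isoperimetry to these quantities is due to Talenti \cite{Ta2} and McDonald \cite{Mc}; see also \cite{GP}.

\begin{proposition}\label{propSym}
Suppose that $\Vol(\partial\Omega)\geq I_w(\Vol\Omega)$ for all smooth open sets $\Omega\Subset D$. Then $E_j^*\leq E_j^w$ for all $j$. If $\tors_1(D)=\tors_1(D^*)$, then $\Vol(\partial D)=\Vol(\partial D^*)$.
\end{proposition}

\begin{proof}
Let $V(t)=\Vol\{E_j>t\}$. For almost every $t\in(0,\max E_j)$, the coarea formula, the Cauchy--Schwarz inequality and the divergence theorem give
\begin{equation}\label{level}
I_w(V(t))^2\leq\Vol(\{E_j=t\})^2\leq-V'(t)\int_0^{V(t)}jE_{j-1}^\sharp .
\end{equation}
Dividing by the left side and integrating in $t$, we obtain
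\[
E_j^\sharp(v)\leq\int_v^{\Vol D}\frac1{I_w(x)^2}\Bigl(\int_0^xjE_{j-1}^\sharp\Bigr)dx .
\]
On $D^*$ this is an equality, so the first assertion follows by induction.

If $\tors_1(D)=\tors_1(D^*)$, then $E_1^*=E_1^w$, and equality holds in \eqref{level} for $j=1$ and almost every $t$. By Hopf's lemma the level sets converge smoothly to $\partial D$ as $t\to0$. This proves the second assertion.
\end{proof}

\section{Main results}

We write $\lambda_1$ for the first Dirichlet eigenvalue.

\begin{theorem}\label{thmMain}
Let $\{N^n,P^m,M_w^m\}$ be a minimizing comparison constellation, $3\leq m\leq n$. Then every domain $D\subset P$ satisfies
\begin{equation}\label{main}
\Vol(\partial D)\geq\Vol(\partial D^*),\qquad\tors_1(D)\leq\tors_1(D^*).
\end{equation}
Moreover $\tors_j(D)\leq\tors_j(D^*)$ for all $j$, and $\lambda_1(D)\geq\lambda_1(D^*)$.

Suppose that the radial curvature of the model is strictly decreasing and that equality holds in one of the inequalities \eqref{main}. Then $p\in D$, the domain $D$ is the image under $\exp_p$ of a centered ball in $T_pP$, and $D$ is isometric to $D^*$.
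\end{theorem}

All these inequalities are equalities for the centered balls of the totally geodesic submanifold $M_w^m\subseteq M_w^n$. They are therefore sharp for every volume and every codimension.

\begin{proof}
Since $P$ is area-minimizing, Theorem \ref{thmFill} gives $\Vol(\partial\Omega)\geq I_w(\Vol\Omega)$ for $\Omega=D$ and for every smooth open set $\Omega\Subset D$. The inequalities for $\tors_j$ follow from Proposition \ref{propSym}. The eigenfunction expansion of the constant function gives $\lambda_1^{-1}=\lim_j(\tors_j/j!)^{1/j}$, and hence the inequality for $\lambda_1$.

Suppose that equality holds, and write $D^*=B_R^w$. By Proposition \ref{propSym} we have $\Vol(\partial D)=\sigma_kw(R)^k$ in either case. Let $S=\partial D$. Theorem \ref{thmFill} gives
\[
\Mass(S')\geq I_w\bigl(\Vol D-\Fill(S-S')\bigr)
\]
for all cycles $S'$ close to $S$. So $S$ is $\Lambda$-minimal for every $\Lambda>k\eta(R)$, and $|H|\leq\eta(R)$. The function $w^2\eta'$ is non-positive and, by \eqref{etamono}, strictly increasing, so $\eta'(R)<0$. By Theorem \ref{thmMass}, $r=R$ on $\partial D$.

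We finish with the radial argument of \cite{MP,HMP}. Since $a>0$ for $r>0$, we have $(w^m/w')'<mw^{m-1}$, and hence $m\eta q>1$. As $P$ is minimal, \eqref{hess} gives
\[
\Div_P(q\nabla r)\geq1+(m\eta q-1)\bigl(1-|\nabla^Pr|^2\bigr).
\]
The integral of the left side over $D$ is at most $q(R)\Vol(\partial D)=\Vol D$. Hence $\nabla r$ is tangent to $D$ away from $p$, it is the outer conormal along $\partial D$, and equality holds in \eqref{hess} on $TD$. So $D$ is a union of radial geodesics of length $R$ issuing from $p$, and their initial vectors fill the unit sphere of $T_pP$. Equality in \eqref{hess} shows that the induced metric is $dr^2+w^2g_{S^{m-1}}$.
\end{proof}

\section{Intrinsic Versions}

For $P=N$ we obtain a Cartan--Hadamard inequality with a variable curvature bound. It has an exact converse.

\begin{theorem}\label{thmIntr}
For an admissible model $M_w^m$, $m\geq3$, the following are equivalent:
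\begin{enumerate}[(i)]
\item $M_w^m$ is balanced from above;
\item $\Vol(\partial\Omega)\geq I_w(\Vol\Omega)$ for every precompact smooth open set $\Omega$ in every $N^m$ dominated by $w$;
\item $\tors_1(D)\leq\tors_1(D^*)$ for every domain $D$ in every $N^m$ dominated by $w$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{thmFill} shows that (i) implies (ii), and Proposition \ref{propSym} that (ii) implies (iii).

Suppose that (i) fails. By Lemma \ref{lemBal} there are $r_1<r_2$ with
\[
\frac{\tors_1(B_{r_1}^w)}{\Vol B_{r_1}^w}>\frac{\tors_1(B_{r_2}^w)}{\Vol B_{r_2}^w}.
\]
Define $\Theta>1$ by $\Theta^k\Vol B_{r_1}^w=\Vol B_{r_2}^w$. For large $j$, add to $a$ a non-negative smooth bump supported in $(0,1/j)$, choosing its height so that the resulting warping function has $w_j'(1/j)=\Theta$. By Remark \ref{remSturm}, the manifold $M_{w_j}^m$ is dominated by $w$.

By convexity $w_j(1/j)\leq\Theta/j$, so $w_j\to\Theta w$ locally uniformly. The balls $D_j=B_{r_1}^{w_j}$ therefore satisfy
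\[
\Vol D_j\to\Vol B_{r_2}^w,\qquad\tors_1(D_j)\to\Theta^k\tors_1(B_{r_1}^w)>\tors_1(B_{r_2}^w).
\]
Thus (iii) fails for large $j$.
\end{proof}

Since $M_{w_j}^m$ is area-minimizing in $M_{w_j}^n$, the balance condition in Theorem \ref{thmMain} is necessary in every codimension.

\section{Average mean exit time function}

The quotient $\tors_1/\Vol$ was studied in \cite{MP,HMP} along the exhaustion by extrinsic balls. Theorem \ref{thmMain} gives its sharp upper bound at each volume, whatever the shape of the domain.

\begin{corollary}
Let $\{N^n,P^m,M_w^m\}$ be a minimizing comparison constellation with $a\not\equiv0$. Then $a_\infty=\lim_{r\to\infty}a(r)$ is finite, and every domain $D\subset P$ satisfies
\[
\frac{\tors_1(D)}{\Vol D}\leq\frac1{\Vol D^*}\int_{D^*}q^2\leq\frac1{(m-1)^2a_\infty}.
\]
The middle term tends to the right side as $\Vol D\to\infty$.
\end{corollary}

\begin{proof}
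The first inequality is \eqref{main}. Since $\eta$ is positive and $\eta'=a-\eta^2\leq0$, the function $a$ is bounded and $\eta\to\sqrt{a_\infty}$. By L'Hospital's rule, the non-decreasing function $q$ tends to $1/((m-1)\sqrt{a_\infty})$.
\end{proof}

\end{document}
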